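\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\mR{{\mathbb R}}
\def\mZ{{\mathbb Z}}
\def\mS{{\mathbb S}}
\def\mE{{\mathbb E}}
\def\mP{{\mathbb P}}
\def\bE{{\mathbf E}}
\def\bP{{\mathbf P}}
\def\cC{{\mathcal C}}
\def\cT{{\mathcal T}}
\def\sF{{\mathscr F}}
\def\sK{{\mathscr K}}
\def\sL{{\mathscr L}}
\def\fb{{\mathfrak b}}
\def\e{{\mathrm e}}
\def\i{{\mathrm i}}
\def\dif{{\mathrm d}}
\def\eps{\varepsilon}
\def\geq{\geqslant}
\def\leq{\leqslant}
\allowdisplaybreaks

\begin{document}

\title[Strong solutions below the regularity $1-\alpha/2$]{Strong solutions of SDEs driven by stable processes below the regularity $1-\alpha/2$}
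\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\dif X_t=b(X_t)\dif t+\dif L_t$ in dimension $d\geq2$, where $L$ is an isotropic $\alpha$-stable process with $\alpha\in(1,2]$. The drift is a fixed realization of a Gaussian field of regularity $\beta\in(\frac{1-\alpha}{2},1-\frac\alpha2)$, plus an arbitrary smoother field. We prove that a strong solution exists, and is pathwise unique, if and only if the principal eigenvalue of an explicit elliptic operator on the sphere is non-positive. For isotropic gradient fields this condition is $\beta\geq(\sqrt d-\alpha)/2$. In every dimension, we obtain one potential whose gradient, added to any bounded measurable drift, makes the equation strongly well posed. Uniqueness in this range is caused by the coalescence of trajectories.
\end{abstract}

\maketitle

\section{Introduction}

A non-local operator with rough coefficients can be studied through its resolvent or through It\^o's calculus, and the two approaches do not require the same regularity. A basic example is the operator
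\begin{align}
\sL f:=\Delta^{\frac\alpha2}f+b\cdot\nabla f,\qquad \Delta^{\frac\alpha2}:=-(-\Delta)^{\frac\alpha2},\quad \alpha\in(1,2],\label{oper}
\end{align}
and the corresponding stochastic differential equation (SDE)
\begin{align}
\dif X_t=b(X_t)\dif t+\dif L_t,\qquad X_0=x\in\mR^d.\label{sde}
\end{align}
Here $L$ is the isotropic $\alpha$-stable process, which is a Brownian motion when $\alpha=2$. The law of $X$ is uniquely determined as soon as $b$ has H\"older--Besov regularity greater than $(1-\alpha)/2$, see \cite{FIR,CM}. Whether $X$ is a function of the noise is a finer question. The aim of this paper is to answer it for Gaussian drifts of regularity
\begin{align}
\frac{1-\alpha}{2}<\beta<1-\frac\alpha2.\label{range}
\end{align}

The upper end of \eqref{range} is where the general theory of strong solutions stops. For $\alpha=2$, Zvonkin \cite{Zv} and Veretennikov \cite{Ve} treated bounded measurable drifts, and Krylov and R\"ockner \cite{KR} treated integrable ones. For $\alpha<2$, Priola \cite{Pr} proved pathwise uniqueness for H\"older drifts of order greater than $1-\alpha/2$, see also \cite{CSZ,CZZ}. Zhang \cite{Zh} allowed fractional Sobolev drifts of the same order. Xie and Xu \cite{XX}, whose paper is our starting point, extended this to noises with a state-dependent jump intensity. They take $b$ locally bounded and locally in $W^{\theta,p}$, with $\theta>1-\alpha/2$ and $p>2d/\alpha$.

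In dimension one the whole range \eqref{range} is covered by Bass and Chen \cite{BC} for $\alpha=2$, and by Athreya, Butkovsky and Mytnik \cite{ABM} for $\alpha<2$. No such uniform statement holds in the plane. Hess-Childs and Rowan \cite{HR} recently constructed, for Brownian noise, time-dependent drifts of any small negative regularity for which pathwise uniqueness fails. They list stable noise and generic random drifts among the open problems. See also \cite{CHR} for uniqueness thresholds for random H\"older velocity fields.

We now describe our results and compare them with these works.

First, strong solutions do exist inside \eqref{range} in dimension $d\geq2$, for natural drifts with no monotonicity or one-dimensional structure. To our knowledge this was not known, even for Brownian noise. For the gradient of an isotropic Gaussian potential, \eqref{sde} is strongly well posed exactly when
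$$
\beta\geq\frac{\sqrt d-\alpha}{2}.
$$
For $d=1$ this number is the exponent of \cite{ABM}, and for $d=4$ it is the exponent of \cite{Pr}. Dimensions two and three have thresholds of their own.

Second, the formula above is a special case of a necessary and sufficient condition, valid for Gaussian fields with an arbitrary smooth angular spectrum. The critical case is included. When the condition fails, there is no strong solution at all.

Third, the answer does not change when any smoother drift is added. As a consequence, in every dimension there is a single potential $V$ such that \eqref{sde} with drift $\nabla V+b_*$ is strongly well posed for every bounded measurable $b_*$.

The mechanism is as follows. Put $h=\beta+\alpha/2$. After Zvonkin's transformation, the difference $Z$ of two solutions is essentially a martingale with covariance of size $|Z|^{2h}$. The usual proofs bound this covariance from above, and so they need $h\geq1$. However, a martingale whose fluctuations are mostly radial is absorbed at zero, as in the theorem of Yamada and Watanabe \cite{YW}. We therefore identify the covariance instead of bounding it. It depends on the position of $X$ at scale $|Z|$. That position is renewed in a time $|Z|^\alpha$, whereas $Z$ needs the much longer time $|Z|^{2-2h}$ to double. Hence only a spatial average of the covariance matters.

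The averaged dynamics is the two-point motion of the Kraichnan model, in which the velocity is white in time. The isotropic phase diagram of that model was found by Gaw\c edzki and Vergassola \cite{GV} and by E and Vanden-Eijnden \cite{EV}, and was established for Brownian vector fields by Le Jan and Raimond \cite{LR}. The threshold in Corollary \ref{iso} is their boundary of the coalescing phase. Averaging by separation of time scales is also classical, see \cite{KP}. What is new here is that this model governs \eqref{sde} for a frozen, time-independent drift. The approximation holds uniformly in space, with an error that is a power of the separation. This precision comes from using a different Zvonkin transformation at each scale.

Section 2 states the main result. Sections 3 and 4 are preparatory and treat, respectively, the resolvent of $\sL$ and the random drift. Section 5 contains the estimates on solutions and the averaging of the two-point motion. The main result is proved in Section 6. The letters $c$ and $C$ denote positive constants that may change from line to line.

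\section{Main result}

Throughout, $d\geq2$, $\alpha\in(1,2]$ and $\mE\e^{\i\xi\cdot L_t}=\e^{-t|\xi|^\alpha}$. Let $(\Delta_j)_{j\geq-1}$ be the Littlewood--Paley blocks on $\mR^d$, and let $\Pi_n:=\sum_{j<n}\Delta_j$. The H\"older--Besov space $\cC^s=B^s_{\infty,\infty}(\mR^d)$ has the norm
$$
\|f\|_s:=\sup_{j\geq-1}2^{js}\|\Delta_jf\|_\infty .
$$
It is the usual H\"older space for $s\in(0,1)$, and $L^\infty\subset\cC^0$. We write $b_n:=\Pi_nb$.

The following notation covers both kinds of noise. If $\alpha<2$, let $\nu$ be the L\'evy measure of $L$, let $M$ be its compensated jump measure, and set
$$
H:=L^2(\nu),\qquad Df(x)(z):=f(x+z)-f(x).
$$
If $\alpha=2$, let $M:=L/\sqrt2$, $H:=\mR^d$ and $Df:=\sqrt2\,\nabla f$. In both cases, the stochastic integral of a bounded predictable $H$-valued process $F$ satisfies
$$
\mE\Big|\int_0^t\langle F_r,\dif M_r\rangle\Big|^2=\mE\int_0^t\|F_r\|_H^2\dif r .
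$$

Since $b$ may be a distribution, we use the standard martingale formulation (cf. \cite{FIR,CM}), keeping the noise in the identity.

\begin{definition}\label{sol}
Let $b\in\cC^s$ for some $s>(1-\alpha)/2$. We call $(p,v)$ a test pair if $p\in\mR^d$, $v\in\cC^{\alpha+s'}$ for some $s'>(1-\alpha)/2$, and $f:=p\cdot b+\sL v$ is a bounded uniformly continuous function. Let $L$ be an $(\sF_t)$-L\'evy process, where $(\sF_t)$ satisfies the usual conditions. An adapted c\`adl\`ag process $X$ is a solution with drift $b$ and noise $L$ if, for every test pair, almost surely for all $t\geq0$,
\begin{align}
p\cdot(X_t-X_0-L_t)+v(X_t)-v(X_0)=\int_0^tf(X_r)\dif r+\int_0^t\langle Dv(X_{r-}),\dif M_r\rangle.\label{ito}
\end{align}
It is a strong solution of \eqref{sde} if $X_0=x$ and $X$ is adapted to the completed filtration of $L$.
\end{definition}

The product $b\cdot\nabla v$ is defined by \eqref{prod} below. Lemma \ref{basic} shows that Definition \ref{sol} is the classical notion when $b$ is H\"older continuous. In general it gives $X_t=X_0+\lim_n\int_0^tb_n(X_r)\dif r+L_t$.

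Our assumptions on the random drift are:
\begin{enumerate}
\item[{\bf (H$\beta$)}] $\beta$ satisfies \eqref{range}. We set
$$
h:=\beta+\tfrac\alpha2\in(\tfrac12,1),\qquad a:=2-2h\in(0,1).
$$
\item[{\bf (HQ)}] $Q$ is a smooth even function on $\mS^{d-1}$ with values in the real symmetric non-negative $d\times d$ matrices, and $\int_{\mS^{d-1}}Q(\omega)\dif\omega$ is positive definite. We put $Q(\xi):=Q(\xi/|\xi|)$ for $\xi\neq0$.
\end{enumerate}
Let $(G_k)_{k\in\mZ^d\setminus\{0\}}$ be standard complex Gaussian vectors in $\mathbb C^d$, independent apart from the relation $G_{-k}=\overline{G_k}$. Their law is denoted by $\bP$. Define the real periodic field
\begin{align}
\fb(x):=\sum_{k\neq0}|k|^{-\frac d2-\beta}\,Q(k)^{\frac12}G_k\,\e^{\i k\cdot x}.\label{field}
\end{align}
Almost surely, $\fb\in\cC^s$ for every $s<\beta$. The realization of $\fb$ is frozen, and $\mP,\mE$ refer only to the space carrying the noise.

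The criterion involves the matrix
\begin{align}
\Sigma(\zeta):=4\int_{\mR^d}\frac{1-\cos(\xi\cdot\zeta)}{|\xi|^{d+2h}}\,Q(\xi)\dif\xi=c_h\int_{\mS^{d-1}}|\omega\cdot\zeta|^{2h}Q(\omega)\dif\omega,\label{Sigma}
\end{align}
where $c_h>0$, and the operator
$$
\sK\varphi(\zeta):=\tfrac12\Sigma(\zeta):\nabla^2\varphi(\zeta).
$$
The matrix $\Sigma$ is homogeneous of degree $2h$. By {\bf (HQ)}, it is positive definite for $\zeta\neq0$. It is also smooth there, because $\Sigma(Oe_1)=c_h\int|\omega_1|^{2h}Q(O\omega)\dif\omega$ depends smoothly on the rotation $O$. Thus the restriction of $\sK$ to functions homogeneous of degree $a$ is an elliptic operator with smooth coefficients on the compact connected manifold $\mS^{d-1}$. Let $\Lambda$ be its principal eigenvalue, given by the Krein--Rutman theorem. It is the unique real number for which there is a smooth function $\Psi>0$ on $\mR^d\setminus\{0\}$, homogeneous of degree $a$, with
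\begin{align}
\sK\Psi(\zeta)=\Lambda|\zeta|^{-a}\Psi(\zeta).\label{eig}
\end{align}

\begin{theorem}\label{main}
Assume {\bf (H$\beta$)} and {\bf (HQ)}. For $\bP$-almost every $\fb$, the following statements hold for all $\beta_*>\beta$, all $b_*\in\cC^{\beta_*}$ and all $x\in\mR^d$, with $b:=\fb+b_*$.
\begin{enumerate}[(i)]
\item SDE \eqref{sde} has a weak solution, and the law of $(X,L)$ is unique.
\item If $\Lambda\leq0$, then pathwise uniqueness holds and there is a strong solution $X(x)$. The solutions with drifts $b_n$ converge to it in probability, locally uniformly in time. Moreover, there is $C=C(b)$ such that for all $x,y\in\mR^d$ and $t>0$,
\begin{align}
\mP\big(X_r(x)=X_r(y)\text{ for all }r\geq t\big)\geq1-C(1+t^{-1})|x-y|^{1-h}.\label{coal}
\end{align}
\item If $\Lambda>0$, then \eqref{sde} has no strong solution. There are two solutions starting from $x$, with the same noise, which almost surely differ on every interval $[0,t]$, $t>0$.
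\end{enumerate}
\end{theorem}

Part (i) is essentially known \cite{FIR,CM}. We include its proof because the same lemmas are needed for (ii) and (iii).

\begin{corollary}\label{iso}
Assume {\bf (H$\beta$)}, let $\wp\in[0,1]$, and take the isotropic spectrum
$$
Q(\omega)=\wp\,\omega\otimes\omega+\frac{1-\wp}{d-1}(I-\omega\otimes\omega).
$$
Then alternative (ii) of Theorem \ref{main} holds if $\wp(\alpha+2\beta)^2\geq d$, and alternative (iii) holds otherwise. In particular, for a gradient field $(\wp=1)$ a strong solution exists if and only if $\beta\geq(\sqrt d-\alpha)/2$.
\end{corollary}

\begin{corollary}\label{pot}
Let $d\geq2$, $\alpha\in(1,2]$, and let $\beta$ satisfy \eqref{range}. There is a periodic function $V$, with $\nabla V\in\cC^s$ for all $s<\beta$, which has the following property. For every $\beta_*>\beta$, $b_*\in\cC^{\beta_*}$, $x\in\mR^d$ and real $\kappa_0\neq0$, SDE \eqref{sde} with drift $\kappa_0\nabla V+b_*$ has a pathwise unique strong solution. If $\beta<0$, this covers every bounded measurable $b_*$.
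\end{corollary}

\begin{remark}\rm
(1) For Brownian motion in an isotropic Gaussian potential, the threshold is $\beta=\sqrt2/2-1$ in the plane and $\beta=\sqrt3/2-1$ in $\mR^3$. In dimension $d\geq4$, an isotropic field satisfying {\bf (H$\beta$)} always falls under (iii). So does an isotropic divergence-free field in any dimension $d\geq2$. The potential in Corollary \ref{pot} is anisotropic.

(2) If $\alpha<2$ and $\beta>0$, the drift is a H\"older function. The theorem then concerns the classical integral equation.

(3) Above the regularity $1-\alpha/2$, solutions with H\"older drift form a flow of homeomorphisms \cite{Pr,CSZ}. By \eqref{coal}, the strong solutions obtained here do not.

(4) We do not treat $\beta=1-\alpha/2$, the case $\alpha\leq1$, or the state-dependent jump intensities of \cite{XX}.
\end{remark}

\section{Resolvent estimates}

Let $\cT_t$ be the semigroup of $L$, and let $R_\mu:=\int_0^\infty\e^{-\mu t}\cT_t\dif t$. Besides Bernstein's inequalities, we use two standard facts from Littlewood--Paley theory, see \cite[Chapter 2]{BCD}. The first is Bony's product estimate
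\begin{align}
\|fg\|_s\leq C\|f\|_s\|g\|_r,\qquad r>|s|.\label{prod}
\end{align}
The second is the bound $\|\Delta_j\cT_tf\|_\infty\leq C\e^{-ct2^{j\alpha}}\|\Delta_jf\|_\infty$ for $j\geq0$. It gives
\begin{align}
\|\Delta_jR_\mu f\|_\infty\leq C(\mu+2^{j\alpha})^{-1}\|\Delta_jf\|_\infty,\qquad j\geq-1,\ \mu\geq1.\label{res}
\end{align}
In particular, $R_\mu:\cC^s\to\cC^{\alpha+s}$ is bounded uniformly in $\mu\geq1$.

\begin{lemma}\label{Dlem}
If $\frac\alpha2<\gamma<1+\frac\alpha2$, then for all $x,\zeta\in\mR^d$,
$$
\|Df(x)\|_H\leq C\|f\|_\gamma,\qquad \|Df(x+\zeta)-Df(x)\|_H\leq C\|f\|_\gamma|\zeta|^{\gamma-\frac\alpha2}.
$$
\end{lemma}

\begin{proof}
Let $g$ be bounded, with spectrum in a ball of radius $C2^j$ around the origin. By Bernstein's inequality, $|\nabla g|\leq C2^j\|g\|_\infty$, and so $|g(x+z)-g(x)|\leq C(1\wedge2^j|z|)\|g\|_\infty$. Hence
\begin{align}
\|Dg(x)\|_H\leq C2^{j\alpha/2}\|g\|_\infty.\label{Dblock}
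\end{align}
Apply this to $\Delta_jf$ and to $\Delta_jf(\cdot+\zeta)-\Delta_jf$. The latter is bounded by $C(1\wedge2^j|\zeta|)2^{-j\gamma}\|f\|_\gamma$. Summing over $j$ gives both claims.
\end{proof}

For $s>(1-\alpha)/2$ we put
$$
\sigma(s):=\frac{\alpha+s-1-|s|}{2\alpha}\in(0,1).
$$

\begin{lemma}\label{pde}
Let $\frac{1-\alpha}2<s<1$ and $\|b\|_s\leq K$. There are $\mu_0\geq1$ and $C$, depending only on $d,\alpha,s,K$, such that for $\mu\geq\mu_0$ and $f\in\cC^s$ the equation $\mu v-\sL v=f$ has a unique solution $v\in\cC^{\alpha+s}$. It satisfies
\begin{gather}
\|v\|_{\alpha+s}\leq C\|f\|_s,\qquad \|\nabla v\|_\infty+\|b\cdot\nabla v\|_s\leq C\mu^{-\sigma(s)}\|f\|_s,\label{v1}\\
\|v\|_\infty\leq C\mu^{-\frac{1+\alpha}{2\alpha}}\|f\|_s,\qquad \sup_x\|Dv(x)\|_H\leq C\mu^{-\frac1{2\alpha}}\|f\|_s.\label{v2}
\end{gather}
The solution depends continuously on $(b,f)\in\cC^s\times\cC^s$. It belongs to $C_b^\infty$ if $b$ and $f$ do.
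\end{lemma}

\begin{proof}
Put $r:=\alpha+s-\alpha\sigma(s)$, so that $r>1+|s|$. By \eqref{res}, $\|R_\mu F\|_r\leq C\mu^{-\sigma(s)}\|F\|_s$. By \eqref{prod}, it follows that
$$
\|\nabla R_\mu F\|_\infty+\|b\cdot\nabla R_\mu F\|_s\leq C\mu^{-\sigma(s)}\|F\|_s.
$$
The equation is equivalent to $v=R_\mu F$ with $F=f+b\cdot\nabla R_\mu F$. For large $\mu$, the contraction principle gives a unique $F\in\cC^s$, and $\|F\|_s\leq2\|f\|_s$. This proves \eqref{v1}.

Since $s>(1-\alpha)/2$, we have $\|\Delta_jF\|_\infty\leq C2^{j(\alpha-1)/2}\|f\|_s$. By \eqref{res} and \eqref{Dblock}, the bounds \eqref{v2} follow from
$$
\sum_j\frac{2^{j(\alpha-1)/2}}{\mu+2^{j\alpha}}\leq C\mu^{-\frac{1+\alpha}{2\alpha}},\qquad
\sum_j\frac{2^{j(\alpha-1/2)}}{\mu+2^{j\alpha}}\leq C\mu^{-\frac1{2\alpha}}.
$$
Continuity follows by applying \eqref{v1} to the difference of two solutions. For smooth data, each use of the identity $v=R_\mu(f+b\cdot\nabla v)$ gains $\alpha-1>0$ derivatives.
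\end{proof}

\section{Averaging properties of the random drift}

Let $u_0$ be the periodic mean-zero solution of $-\Delta^{\frac\alpha2}u_0=\fb$. Its Fourier coefficients are
$$
\hat u_k=|k|^{-\frac d2-\beta-\alpha}Q(k)^{\frac12}G_k.
$$
For $J=(J^1,\dots,J^d)\in H^d$, let $JJ^*$ be the matrix with entries $\langle J^i,J^j\rangle_H$. Define
$$
J_0(x,\zeta):=Du_0(x+\zeta)-Du_0(x),\qquad \Gamma(x,\zeta):=J_0J_0^*(x,\zeta).
$$
The next proposition says that $\Gamma(\cdot,\zeta)$ is close to $\Sigma(\zeta)$ once it is averaged on a scale slightly larger than $|\zeta|$. It is the only property of $\fb$ used later.

\begin{proposition}\label{env}
The following hold $\bP$-almost surely.
\begin{enumerate}[(i)]
\item For every $s<\beta$, $\fb\in\cC^s$ and $u_0\in\cC^{\alpha+s}$.
\item For every rational $\eps\in(0,1)$ there is $C$ such that
\begin{align}
\sup_x\big|\cT_t\Gamma(\cdot,\zeta)(x)-\Sigma(\zeta)\big|\leq C|\zeta|^{2h+\frac{\eps a}4}\label{ave}
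\end{align}
whenever $0<|\zeta|\leq1$ and $t\geq|\zeta|^{\alpha(1-\eps)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The Gaussian vector $\Delta_j\fb(x)$ has variance at most $C2^{-2j\beta}$. Bernstein's inequality on the torus gives $\bE\|\Delta_j\fb\|_\infty^q\leq C_q2^{j(d-\beta q)}$ for every $q\geq2$. The claim follows from the Borel--Cantelli lemma. The argument for $u_0$ is the same.

(ii) Put $\rho:=|\zeta|$ and $m_k:=\e^{\i k\cdot\zeta}-1$. Let $d_k:=D(\e^{\i k\cdot})(0)$, an element of the complexification of $H$. Then $\|d_k\|^2_H=2|k|^\alpha$, and
\begin{align}
\cT_t\Gamma(\cdot,\zeta)(x)=\sum_{k,l}m_k\overline{m_l}\,\langle d_k,d_l\rangle_H\,\e^{-t|k-l|^\alpha}\e^{\i(k-l)\cdot x}\,\hat u_k\hat u_l^*.\label{chaos}
\end{align}
The computations below are made for partial sums and passed to the limit in $L^2(\bP)$.

The mean of \eqref{chaos} is $\sum_{k\neq0}F(k)$, where $F(\xi):=4(1-\cos(\xi\cdot\zeta))|\xi|^{-d-2h}Q(\xi)$. We have
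$$
|F(\xi)|\leq C\rho^2|\xi|^{2-d-2h},\qquad |\nabla F(\xi)|\leq C\rho^2|\xi|^{1-d-2h}.
$$
The first bound is integrable near zero, and the second is summable at infinity, because $\frac12<h<1$. Comparing $F(k)$ with the integral of $F$ over the unit cube centred at $k$, we get
\begin{align}
\big|\bE\,\cT_t\Gamma(\cdot,\zeta)(x)-\Sigma(\zeta)\big|\leq C\rho^2=C\rho^{2h+a}.\label{mean}
\end{align}

Next let $t\leq1$, $R:=t^{-1/\alpha}$ and $w_k:=(1\wedge\rho|k|)^2|k|^{-d-2h}$. By Wick's formula, the variance of each entry of \eqref{chaos} is at most
$$
C\sum_{k,l}w_kw_l\,\e^{-2t|k-l|^\alpha}.
$$
We have $\sum_kw_k\leq C\rho^{2h}$ and $w_l\leq\rho^2|l|^{a-d}$. Splitting the sum over $l$ at $|l|=R$ gives
$$
\sum_lw_l\,\e^{-2t|k-l|^\alpha}\leq\rho^2\sum_{0<|l|\leq R}|l|^{a-d}+\rho^2R^{a-d}\sum_l\e^{-2t|k-l|^\alpha}\leq C\rho^2R^a.
$$
The variance is therefore at most $C\rho^{4h}(\rho R)^a$.

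Now take $2^{-j-1}<\rho\leq2^{-j}$ and $t_j:=2^{-(j+1)\alpha(1-\eps)}$. At $t=t_j$, the standard deviation is at most $C2^{-j(2h+\eps a/2)}$. The centred variable belongs to the second Wiener chaos, on which all $L^q$ norms are equivalent \cite[Theorem 5.10]{Ja}. Together with \eqref{mean}, this yields, for every $q\geq2$,
$$
\bP\Big(\big|\cT_{t_j}\Gamma(\cdot,\zeta)(x)-\Sigma(\zeta)\big|>2^{-j(2h+\eps a/4)}\Big)\leq C_q2^{-jq\eps a/4}.
$$
Apply this on a $2^{-4j}$-net of the set $[0,2\pi]^d\times\{2^{-j-1}<|\zeta|\leq2^{-j}\}$. The net has at most $C2^{8jd}$ points. Taking $q$ large, the Borel--Cantelli lemma gives \eqref{ave} on the nets, with $t=t_j$.

By (i) and Lemma \ref{Dlem}, $\Gamma$ is almost surely H\"older continuous of order $\frac12$ in $(x,\zeta)$. The same is true of $\cT_{t_j}\Gamma$, with the same constant, and of $\Sigma$ on the unit ball. Passing from the net to all points thus costs $C2^{-2j}$, which is admissible since $2h+\eps a/4<2$. Finally, $|\zeta|^{\alpha(1-\eps)}\geq t_j$, and $\cT_{t-t_j}$ is a contraction that preserves constants. This gives \eqref{ave} for all the required $t$.
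\end{proof}

\section{Drift estimates and Zvonkin's transformation}

We shall often use the following consequence of Definition \ref{sol}. Let $X$ be a solution, $T$ a stopping time, and $B\subset\{T<\infty\}$ an event of $\sF_T$ with positive probability. Under $\mP(\cdot\,|B)$, the process $X_{T+\cdot}$ is a solution with noise $L_{T+\cdot}-L_T$. Every estimate proved for solutions started at time zero therefore holds conditionally on $\sF_T$.

\subsection{Drift estimates and compactness}

In this subsection $b$ is any field with $\|b\|_s\leq K$, where $\frac{1-\alpha}2<s<1$. Let $u$ be the vector-valued solution of $\mu u-\sL u=b$. Then $(e_i,u^i)$ is a test pair for each $i$. For a solution $X$, writing $A_t:=X_t-X_0-L_t$, we obtain Zvonkin's identity
\begin{align}
A_t+u(X_t)-u(X_0)=\mu\int_0^tu(X_r)\dif r+\int_0^t\langle Du(X_{r-}),\dif M_r\rangle.\label{zvon}
\end{align}

\begin{lemma}\label{basic}
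Let $X$ be a solution.
\begin{enumerate}[(i)]
\item $\int_0^tb_n(X_r)\dif r\to A_t$ in probability, locally uniformly in $t$. In particular, $A$ is continuous.
\item For $\tau\leq1/\mu_0$, we have $\mE\sup_{t\leq\tau}|A_t|^2\leq C\tau^{1+1/\alpha}$, with $C=C(d,\alpha,s,K)$.
\item The law of $(X,L)$ is determined by the law of $X_0$.
\end{enumerate}
If $b$ is bounded and uniformly continuous, then Definition \ref{sol} is equivalent to the equation $X_t=X_0+\int_0^tb(X_r)\dif r+L_t$.
\end{lemma}

\begin{proof}
(i) Fix $s'\in(\frac{1-\alpha}2,s)$ and a large $\mu$, and solve $\mu v_n-\sL v_n=b-b_n$. Then $v_n\to0$ in $\cC^{\alpha+s'}$, and $b+\sL v_n=b_n+\mu v_n$. By \eqref{ito},
$$
A_t-\int_0^tb_n(X_r)\dif r=v_n(X_0)-v_n(X_t)+\mu\int_0^tv_n(X_r)\dif r+\int_0^t\langle Dv_n(X_{r-}),\dif M_r\rangle.
$$
The right side tends to zero by \eqref{v2} and Doob's inequality.

(ii) Take $\mu=1/\tau$ in \eqref{zvon}, and use \eqref{v2} and Doob's inequality.

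(iii) Let $g\in C_b^\infty$ and $\mu v-\sL v=g$. Applying \eqref{ito} to $(0,v)$ gives
$$
\mE\Big[\int_0^\infty\e^{-\mu t}g(X_{r+t})\dif t\,\Big|\,\sF_r\Big]=v(X_r),\qquad\mu\geq\mu_0.
$$
Uniqueness of Laplace transforms and induction determine the finite-dimensional distributions of $X$. By (i), $L$ is a limit in probability of fixed functionals of $X$. So the joint law is determined as well.

For the last claim, the test pairs $(e_i,0)$ give the integral equation. Conversely, assume the integral equation and let $(p,v)$ be a test pair. Then $\Delta^{\frac\alpha2}v=f-p\cdot b-b\cdot\nabla v$ is bounded and uniformly continuous, so $\sL\Pi_nv\to\sL v$ uniformly. By Lemma \ref{Dlem}, $D\Pi_nv\to Dv$ uniformly in $H$. It\^o's formula for $\Pi_nv$ gives \eqref{ito} in the limit.
\end{proof}

The next lemma allows small displacements of the approximating solutions. They will be used to construct distinct solutions.

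\begin{lemma}\label{comp}
For $i=1,2$ and $n\geq1$, let $X^{i,n}$ be adapted c\`adl\`ag processes such that
$$
X^{i,n}_t=x+A^{i,n}_t+L_t+K^{i,n}_t,\qquad A^{i,n}_t:=\int_0^tb_{m(i,n)}(X^{i,n}_r)\dif r,
$$
where $m(i,n)\to\infty$ as $n\to\infty$. Assume that $K^{i,n}$ is adapted and has finitely many jumps, between which it is constant. Assume also that its total variation $\mathcal V^{i,n}$, including $|K_0^{i,n}|$, satisfies $\mE\mathcal V^{i,n}\to0$. Then the laws of $(A^{1,n},A^{2,n},L)$ are tight, with the locally uniform topology for the first two components and the Skorokhod topology for the third. For every limit point $(A^1,A^2,L)$, the processes $x+A^i+L$ are solutions with drift $b$ and noise $L$ in a common filtration.
\end{lemma}

\begin{proof}
We drop the index $i$ and write $\sL_n$ for the operator with drift $b_{m(n)}$. These drifts are bounded in $\cC^s$. By It\^o's formula, \eqref{zvon} holds for $A^n$ and the solution $u$ of $\mu u-\sL_nu=b_{m(n)}$, up to an error of at most $\|\nabla u\|_\infty\mathcal V^n$. Taking $\mu=1/\tau$ and using \eqref{v1} and \eqref{v2}, we get for small $\tau$ and any $t_0>0$,
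$$
\mE\sup_{r,t\leq t_0,\,|t-r|\leq\tau}|A^n_t-A^n_r|\leq C\big(\tau^{\frac{1+\alpha}{2\alpha}}+t_0^{\frac12}\tau^{\frac1{2\alpha}}+\mE\mathcal V^n\big).
$$
This proves tightness. Independence of the increments of $L$ from the past passes to the limit. Thus $L$ is a L\'evy process in the augmented filtration generated by $(A^1,A^2,L)$.

Let $(p,v)$ be a test pair, with $f=p\cdot b+\sL v$. Choose $s''\in(\frac{1-\alpha}2,\,s\wedge s'\wedge0)$ and a large $\mu$. Let $v_n\in C_b^\infty$ solve
$$
\mu v_n-\sL_nv_n=\Pi_{m(n)}(\mu v-f+p\cdot b).
$$
By Lemma \ref{pde}, $v_n\to v$ in $\cC^{\alpha+s''}$. Moreover,
$$
p\cdot b_{m(n)}+\sL_nv_n=\mu v_n-\Pi_{m(n)}(\mu v-f)\to f\quad\text{uniformly}.
$$
It\^o's formula for $v_n$ therefore shows that $X^n$ satisfies \eqref{ito} for $(p,v)$, up to an error that tends to zero in probability.

It remains to pass to the limit in the stochastic integral. Replace its integrand by $\chi\,Dv(X^n_{t_k})$ on each interval $(t_k,t_{k+1}]$ of a partition. Here $\chi=1$ if $\alpha=2$, while for $\alpha<2$ it is a continuous function of $z$ with values in $[0,1]$ that vanishes near zero. The map $Dv:\mR^d\to H$ is bounded and uniformly continuous, and $|Dv(x)(z)|\leq C(1\wedge|z|)$ if $\alpha<2$. By tightness, the $L^2$ error is small, uniformly for large $n$, when the mesh is small and $\chi$ is close to $1$. The same holds for the limit process. The resulting sum and all other terms of \eqref{ito} at a fixed time are functionals of $(X,L)$ that are almost surely continuous under the limit law. Hence \eqref{ito} holds in the limit at each fixed time, and then at all times by right continuity.
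\end{proof}

\subsection{Zvonkin's transformation at a given scale}

From now on we fix a realization for which Proposition \ref{env} holds, and we put $b=\fb+b_*$. Decreasing $\beta_*$ if necessary, we assume $\beta<\beta_*<1-\frac\alpha2$. Constants may depend on $\fb$ and $b_*$. For $\varphi\in C^3(\mR^d\setminus\{0\})$, set
$$
[\varphi]_\rho:=\max_{0\leq k\leq3}\ \rho^k\sup_{\rho/4\leq|\zeta|\leq4\rho}|\nabla^k\varphi(\zeta)|.
$$
The following is the key estimate of the paper.

\begin{proposition}\label{key}
There are $s\in(\frac{1-\alpha}2,\beta)$, $\kappa\in(0,1)$, $\rho_*\in(0,\frac14)$ and $c,C>0$ with the following property. Let $0<\rho\leq\rho_*$ and $\|\tilde b-b\|_s\leq\rho$. Let $X,X'$ be solutions with drift $\tilde b$ and the same noise, and suppose that $Z:=X'-X$ satisfies $|Z_0|=\rho$. Put
$$
S:=\inf\{t\geq0:|Z_t|\notin(\rho/2,2\rho)\}.
$$
Then
\begin{align}
c\rho^a\leq\mE(S\wedge1)\leq\mE S\leq C\rho^a,\label{time}
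\end{align}
and for every $\varphi\in C^3(\mR^d\setminus\{0\})$,
\begin{align}
\Big|\mE\varphi(Z_S)-\mE\varphi(Z_0)-\mE\int_0^S\sK\varphi(Z_r)\dif r\Big|\leq C\rho^\kappa[\varphi]_\rho.\label{dynkin}
\end{align}
\end{proposition}

\begin{proof}
Choose a rational $\eps>0$ such that
\begin{align}
2\eps\leq a\wedge(\beta_*-\beta),\qquad \tfrac{1+\alpha}2(1-2\eps)\geq1+2\eps.\label{eps}
\end{align}
Then choose $\eta>0$ so small that $s:=\beta-\eta$ exceeds $\frac{1-\alpha}2$ and $4\eta\leq\eps\sigma$, where $\sigma:=\sigma(s)$. Note that $h-\eta>\frac12$. Put
$$
\kappa:=\min\{\eps\sigma/2,\ \eps a/4\}.
$$
We take $\rho$ small whenever needed. The process $Z$ is continuous by Lemma \ref{basic}(i). Fix $t>0$, let $S_t:=S\wedge t$, and assume $[\varphi]_\rho\leq1$. In Steps 1 and 2 we prove
\begin{align}
\Big|\mE\varphi(Z_{S_t})-\mE\varphi(Z_0)-\mE\int_0^{S_t}\sK\varphi(Z_r)\dif r\Big|\leq C\rho^\kappa\big(1+\rho^{-a}\mE S_t\big).\label{pre}
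\end{align}

{\bf Step 1: the transformation.} Let $\lambda:=\rho^{-\eps}$, and let $u$ solve
$$
\lambda u-\Delta^{\frac\alpha2}u-\tilde b\cdot\nabla u=\tilde b.
$$
By \eqref{v1},
\begin{align}
\|u\|_{\alpha+s}\leq C,\qquad\|\nabla u\|_\infty+\|\tilde b\cdot\nabla u\|_s\leq C\rho^{\eps\sigma}.\label{small}
\end{align}
Since $(\lambda-\Delta^{\frac\alpha2})u_0=\lambda u_0+\fb$, we have
$$
u-u_0=R_\lambda\big(\tilde b\cdot\nabla u+\tilde b-b\big)+R_\lambda(b_*-\lambda u_0).
$$
The first term has norm at most $C\rho^{\eps\sigma}$ in $\cC^{\alpha+s}$. The second has norm at most $C\rho^{-\eps}$ in $\cC^{\alpha+\beta_*}$, because $u_0\in\cC^{\alpha+s}\subset\cC^{\beta_*}$. Put $J(x,\zeta):=Du(x+\zeta)-Du(x)$. For $|\zeta|\leq2\rho$, Lemma \ref{Dlem} and \eqref{eps} give
$$
\|J\|_H+\|J_0\|_H\leq C\rho^{h-\eta},\qquad
\|J-J_0\|_H\leq C\rho^{h-\eta+\eps\sigma}+C\rho^{h+\beta_*-\beta-\eps}\leq C\rho^{h-\eta+\eps\sigma}.
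$$
Consequently,
\begin{align}
|JJ^*-\Gamma|\leq C\rho^{2h-2\eta+\eps\sigma}.\label{JJ}
\end{align}

Define $W:=Z+u(X')-u(X)$. By \eqref{zvon},
$$
\dif W_r=\lambda\big(u(X'_r)-u(X_r)\big)\dif r+\langle J(X_{r-},Z_r),\dif M_r\rangle.
$$
For $\rho/2\leq|\zeta|\leq2\rho$, write $w:=\zeta+u(x+\zeta)-u(x)$. By \eqref{small}, $|w-\zeta|\leq C\rho^{1+\eps\sigma}$. If $\alpha<2$, then also $|J(x,\zeta)(z)|\leq C\rho^{1+\eps\sigma}$ for all $z$. So up to time $S$, the points $W_{r-}$ and $W_r$ and the segment joining them lie in the annulus that defines $[\varphi]_\rho$. It\^o's and Taylor's formulas give
$$
\mE\varphi(W_{S_t})-\mE\varphi(W_0)=\mE\int_0^{S_t}\mathscr A(X_r,Z_r)\dif r,
$$
where
$$
\mathscr A(x,\zeta)=\lambda\big(u(x+\zeta)-u(x)\big)\cdot\nabla\varphi(w)+\tfrac12JJ^*:\nabla^2\varphi(w)+\mathscr R .
$$
The remainder $\mathscr R$ vanishes if $\alpha=2$. If $\alpha<2$, then
$$
|\mathscr R|\leq C\rho^{-3}\int_{\mR^d}|J(z)|^3\nu(\dif z)\leq C\rho^{-2+\eps\sigma}\|J\|_H^2\leq C\rho^{-a-2\eta+\eps\sigma}.
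$$
The first term of $\mathscr A$ is at most $C\rho^{-\eps}\leq C\rho^{-a+\kappa}$ in absolute value. In the second, we use \eqref{JJ} and $|\nabla^2\varphi(w)-\nabla^2\varphi(\zeta)|\leq C\rho^{-2+\eps\sigma}$. Since $\eps\sigma-2\eta\geq\kappa$, we obtain
$$
\big|\mathscr A(x,\zeta)-\tfrac12\Gamma(x,\zeta):\nabla^2\varphi(\zeta)\big|\leq C\rho^{-a+\kappa}.
$$
Also $|\varphi(W_r)-\varphi(Z_r)|\leq C\rho^{\eps\sigma}$ for $r\leq S$. Hence \eqref{pre} follows once we show
\begin{align}
\Big|\mE\int_0^{S_t}F(X_r,Z_r)\dif r\Big|\leq C\rho^\kappa\big(1+\rho^{-a}\mE S_t\big),\label{goal}
\end{align}
where
$$
F(x,\zeta):=\chi(|\zeta|/\rho)\,\big(\Gamma(x,\zeta)-\Sigma(\zeta)\big):\nabla^2\varphi(\zeta).
$$
Here $\chi$ is a fixed smooth function, equal to $1$ on $[\frac12,2]$ and supported in $(\frac14,4)$.

{\bf Step 2: averaging.} For all $x,x',\zeta,\zeta'\in\mR^d$, with $\ell:=|x-x'|+|\zeta-\zeta'|$, we have
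\begin{align}
|F|\leq C\rho^{-a-2\eta},\qquad |F(x,\zeta)-F(x',\zeta')|\leq C\rho^{-a-2\eta}(\ell/\rho)^{\frac12}.\label{Fb}
\end{align}
The first bound follows from Lemma \ref{Dlem}, and it implies the second when $\ell\geq\rho/8$. When $\ell<\rho/8$, either both values vanish, or $|\zeta|$ and $|\zeta'|$ are comparable to $\rho$. In the latter case Lemma \ref{Dlem} gives $|\Gamma(x,\zeta)-\Gamma(x',\zeta')|\leq C\rho^{h-\eta}\ell^{h-\eta}$, while the other factors are Lipschitz at scale $\rho$. Since $h-\eta>\frac12$, \eqref{Fb} follows.

Let $\tau:=\rho^{\alpha(1-2\eps)}$, $t_k:=k\tau$ and $\mE_k:=\mE(\cdot\,|\sF_{t_k})$. For $r\in[0,\tau]$, let $\ell$ be the distance, in the sense of \eqref{Fb}, between
$$
(X_{t_k+r},Z_{t_k+r})\quad\text{and}\quad(X_{t_k}+L_{t_k+r}-L_{t_k},Z_{t_k}).
$$
It is controlled by the increments of the drift parts of $X$ and $X'$. By Lemma \ref{basic}(ii) and \eqref{eps},
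$$
(\mE_k\ell^2)^{\frac12}\leq C\tau^{\frac{1+\alpha}{2\alpha}}\leq C\rho^{1+2\eps}.
$$
Since the increment of $L$ is independent of $\sF_{t_k}$, \eqref{Fb} gives
$$
\big|\mE_kF(X_{t_k+r},Z_{t_k+r})-\cT_rF(\cdot,Z_{t_k})(X_{t_k})\big|\leq C\rho^{-a-2\eta+\eps}.
$$
If $r\geq(4\rho)^{\alpha(1-\eps)}$, then $|\cT_rF(\cdot,\zeta)|\leq C\rho^{-a+\eps a/4}$ for every $\zeta$, by \eqref{ave}. The remaining values of $r$ form a fraction at most $C\rho^{\alpha\eps}$ of $[0,\tau]$, and for them we use the first bound in \eqref{Fb}. Therefore
\begin{align}
\Big|\mE_k\int_{t_k}^{t_{k+1}}F(X_r,Z_r)\dif r\Big|\leq C\tau\rho^{-a+\kappa}.\label{window}
\end{align}
Extending the integral to the end of the last interval that it meets, we have
$$
\Big|\int_0^{S_t}F(X_r,Z_r)\dif r-\sum_{k\geq0}1_{\{S_t>t_k\}}\int_{t_k}^{t_{k+1}}F(X_r,Z_r)\dif r\Big|\leq C\tau\rho^{-a-2\eta}.
$$
The event $\{S_t>t_k\}$ belongs to $\sF_{t_k}$, and $\sum_k\tau\,\mP(S_t>t_k)\leq\mE S_t+\tau$. By \eqref{eps}, $\tau\leq\rho^{1+2\eps}$, so $\tau\rho^{-a-2\eta}\leq\rho^\kappa$. Summing \eqref{window} over $k$ proves \eqref{goal}, and hence \eqref{pre}.

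{\bf Step 3: the exit time.} Apply \eqref{pre} to a constant multiple of $\varphi=|\zeta|^2/\rho^2$. On $\{\rho/2\leq|\zeta|\leq2\rho\}$ we have $\sK\varphi=\rho^{-2}\operatorname{tr}\Sigma\geq c\rho^{-a}$. Thus
$$
c\rho^{-a}\mE S_t\leq4+C\rho^\kappa\big(1+\rho^{-a}\mE S_t\big).
$$
For small $\rho$, letting $t\to\infty$ gives $\mE S\leq C\rho^a$. Then \eqref{dynkin} follows from \eqref{pre} by dominated convergence and linearity in $\varphi$.

Finally, take $\varphi=(|\zeta|/\rho-1)^2$ and $t=1$. We have $\varphi(Z_0)=0$, $\varphi(Z_S)\geq\frac14$, and $|\sK\varphi|\leq C\rho^{-a}$ on the annulus. By \eqref{pre},
$$
\tfrac14\,\mP(S\leq1)\leq C\rho^{-a}\mE(S\wedge1)+C\rho^\kappa.
$$
Since $\mP(S\leq1)\geq1-C\rho^a$, the lower bound in \eqref{time} follows for small $\rho$.
\end{proof}

\section{Proof of the main result}

We first apply Proposition \ref{key} to three functions of the eigenfunction $\Psi$. Put
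$$
g:=\Psi-\Psi^{1+\kappa/2}.
$$
The correction in $g$ absorbs the error in \eqref{dynkin} even when $\Lambda=0$.

\begin{lemma}\label{lyap}
After decreasing $\rho_*$, we have $\Psi/2\leq g\leq\Psi$ on $\{0<|\zeta|\leq2\rho_*\}$, and the following hold in the setting of Proposition \ref{key}. If $\Lambda\leq0$, then
\begin{align}
\mE g(Z_S)\leq\mE g(Z_0),\qquad \mE\Psi^{\frac12}(Z_S)\leq\mE\Psi^{\frac12}(Z_0)-c\rho^{\frac a2}.\label{super}
\end{align}
If $\Lambda>0$, then
\begin{align}
\mE\Psi(Z_S)\geq\mE\Psi(Z_0)+c\rho^a.\label{sub}
\end{align}
\end{lemma}

\begin{proof}
The function $\Psi$ is comparable to $|\zeta|^a$, which gives the first claim. Euler's identity gives $|\nabla\Psi|\geq a\Psi/|\zeta|$, and so $\nabla\Psi\cdot\Sigma\nabla\Psi\geq c|\zeta|^a$. For a smooth function $\Theta$ on $(0,\infty)$,
\begin{align}
\sK\Theta(\Psi)=\Theta'(\Psi)\sK\Psi+\tfrac12\Theta''(\Psi)\,\nabla\Psi\cdot\Sigma\nabla\Psi.\label{chain}
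\end{align}
If $\Lambda\leq0$, it follows from \eqref{eig} that, for small $|\zeta|$,
$$
\sK g\leq-c|\zeta|^{a\kappa/2},\qquad\sK\Psi^{\frac12}\leq-c|\zeta|^{-a/2}.
$$
Moreover, $[g]_\rho\leq C\rho^a$ and $[\Psi^{\frac12}]_\rho\leq C\rho^{a/2}$. By \eqref{time} and \eqref{dynkin}, the expected increments of $g$ and $\Psi^{\frac12}$ are at most
$$
-c\rho^{a+a\kappa/2}+C\rho^{a+\kappa}\qquad\text{and}\qquad-c\rho^{a/2}+C\rho^{a/2+\kappa},
$$
respectively. This proves \eqref{super} for small $\rho$. If $\Lambda>0$, then $\sK\Psi\geq c$, so the expected increment of $\Psi$ is at least $c\rho^a-C\rho^{a+\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) follows from Lemma \ref{comp} with $K^{i,n}=0$, and from Lemma \ref{basic}(iii). The rest of the proof has three steps. We use \eqref{time}, \eqref{super} and \eqref{sub} conditionally at stopping times, as explained at the start of Section 5.

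{\bf Step 1: pathwise uniqueness and strong existence when $\Lambda\leq0$.} Let $X,X'$ be solutions with drift $b$ and the same noise, and let $Z=X'-X$. Let $T$ be a stopping time such that $Z_T=0$ on $\{T<\infty\}$. We claim that $Z$ vanishes after $T$.

Fix $t>0$, $r\in(0,\rho_*]$ and $n\geq1$, and put $\delta:=2^{-n}r$. We follow $|Z|$ through the levels $2^i\delta$, $0\leq i\leq n$. Let $T_0$ be the first time after $T$ at which $|Z|=\delta$. Suppose that $T_k<\infty$ and $|Z_{T_k}|=\rho_k=2^{i_k}\delta$ with $i_k<n$. Let $S_k$ be the first time after $T_k$ at which $|Z|$ equals $\rho_k/2$ or $2\rho_k$. If $|Z_{S_k}|\geq\delta$, put $T_{k+1}:=S_k$. Otherwise, let $T_{k+1}$ be the first time after $S_k$ at which $|Z|=\delta$. Stop at
$$
N:=\min\{k:\ T_k>t\ \text{ or }\ i_k=n\}.
$$
This index is finite, because $Z$ is continuous and moves by at least $\delta/2$ at each step.

We use a discrete version of the logarithmic cut-off of \cite{YW}. Define
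$$
U_k:=\frac{i_k}{n}\,g(Z_{T_k})\quad\text{if }T_k<\infty,\qquad U_k:=0\quad\text{otherwise}.
$$
Then $U_0=0$. On $\{k<N\}$ we have $0\leq U_{k+1}\leq\frac{i_k+1}{n}g(Z_{S_k})$. Indeed, $i_{k+1}\leq i_k+1$ when $T_{k+1}=S_k$, and $U_{k+1}=0$ in the other case. By \eqref{super} and the lower bound in \eqref{time}, on $\{k<N\}$,
$$
\mE(U_{k+1}|\sF_{T_k})\leq U_k+\frac{C}{n}\rho_k^a\leq U_k+\frac Cn\,\mE\big((S_k-T_k)\wedge1\,\big|\,\sF_{T_k}\big).
$$
The intervals $(T_k,S_k)$, $k<N$, are disjoint, and all but the last lie in $[0,t]$. Hence $\sum_{k<N}(S_k-T_k)\wedge1\leq t+1$. Summing over $k$ and using Fatou's lemma, we get
$$
\mE U_N\leq C(t+1)/n.
$$
If $|Z|$ reaches $r$ between times $T$ and $t$, then $i_N=n$ and $U_N\geq cr^a$. This event therefore has probability at most $C(t+1)/(nr^a)$. Letting $n\to\infty$ and then $r\to0$ proves the claim. The choice $T=0$ gives pathwise uniqueness.

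Now let $X^n=x+A^n+L$ be the strong solution with the smooth drift $b_n$. Take any two subsequences of $(A^n)$. By Lemma \ref{comp} and pathwise uniqueness, their joint laws are tight and every limit point is carried by the diagonal. As in Gy\"ongy and Krylov \cite[Lemma 1.1]{GK}, this implies that $A^n$ converges in probability to a process $A$. The process $X(x):=x+A+L$ is adapted to the completed filtration of $L$. It is a solution by Lemma \ref{comp}, since the stochastic integrals in \eqref{ito} are limits of Riemann sums and so \eqref{ito} depends only on the joint law.

{\bf Step 2: coalescence when $\Lambda\leq0$.} Let $Z=X(y)-X(x)$. We may assume $0<|x-y|\leq\rho_*$. Put $T_0:=0$ and $\rho_k:=|Z_{T_k}|$, and let $T_{k+1}$ be the first time after $T_k$ at which $|Z|$ equals $\rho_k/2$ or $2\rho_k$. Let $N:=\inf\{k:\rho_k>\rho_*\}$, and set $T_N:=\lim_kT_k$ if $N=\infty$. Summing the second inequality in \eqref{super}, we obtain for every $m$,
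$$
\mE\Psi^{\frac12}(Z_{T_{N\wedge m}})+c\,\mE\sum_{k<N\wedge m}\rho_k^{a/2}\leq C|x-y|^{a/2}.
$$
Together with \eqref{time}, this gives
$$
\mP(N<\infty)\leq C|x-y|^{a/2},\qquad \mE T_N\leq C\,\mE\sum_{k<N}\rho_k^{a}\leq C|x-y|^{a/2}.
$$
Almost surely on $\{N=\infty\}$, we have $\rho_k\to0$ and $T_N<\infty$, so $Z_{T_N}=0$ by continuity. By Step 1, $Z$ stays at zero after its first zero. Since $a/2=1-h$, \eqref{coal} follows from Markov's inequality. This proves (ii).

{\bf Step 3: the case $\Lambda>0$.} Put $r_j:=2^{-j}\rho_*$. Fix $n\geq1$, let $\delta:=r_n$, and choose $m\geq n$ with $\|b_m-b\|_s\leq\delta$, where $s$ is the exponent in Proposition \ref{key}. Let $X^{1,n}$ solve \eqref{sde} with drift $b_m$. We construct a second process $X^{2,n}$, starting from $x+\delta e_1$, and write $Z^n:=X^{2,n}-X^{1,n}$.

Set $T_0:=0$. Given $T_k$ and $\rho_k:=|Z^n_{T_k}|<r_0$, let $X^{2,n}$ follow the equation with drift $b_m$ and noise $L$ until the first time $T_{k+1}$ at which $|Z^n|$ equals $\rho_k/2$ or $2\rho_k$. If the value reached is $\delta/2$, displace $X^{2,n}$ at that time so that $Z^n$ is doubled. This displacement has size $\delta/2$, and it gives $\rho_{k+1}=\delta$. Once the level $r_0$ is reached, make no further displacements.

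All the $\rho_k$ are at least $\delta$, so Lemma \ref{lyap} applies at each step with $\tilde b=b_m$. A displacement increases $\Psi(Z^n)$, by homogeneity. Hence \eqref{sub} gives
$$
\mE\big(\Psi(Z^n_{T_{k+1}})\,\big|\,\sF_{T_k}\big)\geq\Psi(Z^n_{T_k})+c\rho_k^a
$$
as long as $r_0$ has not been reached. For $0\leq j\leq n$, let $N_j:=\inf\{k:\rho_k=r_j\}$. Since $\Psi(Z^n_{T_k})\leq Cr_j^a$ for $k\leq N_j$, summation yields
\begin{align}
\mE\sum_{k<N_j}\rho_k^a\leq Cr_j^a,\label{sum}
\end{align}
with $C$ independent of $j$ and $n$. In particular, $N_j<\infty$ almost surely.

We draw two conclusions from \eqref{sum}. First, a displacement occurs only at the end of a step with $\rho_k=\delta$. The expected number of displacements is therefore at most $C\delta^{-a}$. Their expected total size, including the initial one, is at most $C\delta^{1-a}$, which tends to zero because $a<1$. Second, \eqref{time} gives $\mE T_{N_j}\leq Cr_j^a$. Hence, for $t>0$ and $j\leq n$,
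$$
\mP\Big(\sup_{r\leq t}|Z^n_r|\geq r_j\Big)\geq1-Cr_j^a/t.
$$

By the first conclusion, Lemma \ref{comp} applies. Along a subsequence we obtain two solutions $X^1,X^2$ of \eqref{sde}, with drift $b$ and the same noise. By the second conclusion and the portmanteau theorem,
$$
\mP\Big(\sup_{r\leq t}|X^2_r-X^1_r|\geq r_j/2\Big)\geq1-Cr_j^a/t\qquad\text{for all }j\text{ and }t.
$$
Letting $j\to\infty$ shows that $X^1$ and $X^2$ almost surely differ on $[0,t]$, for every $t>0$.

The absence of a strong solution follows by Engelbert's argument \cite{En}. Suppose that $X=\Phi(L)$ were a strong solution, with $\Phi$ measurable. By (i), each pair $(X^i,L)$ has the law of $(\Phi(L),L)$. Then $X^1=\Phi(L)=X^2$ almost surely, a contradiction. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{iso}]
By rotation invariance, we may take $\Psi=|\zeta|^a$. Evaluating \eqref{eig} at $e_1$ gives
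$$
\Lambda=\frac a2\big(\operatorname{tr}\Sigma(e_1)-2h\,\Sigma_{11}(e_1)\big).
$$
Let $m:=c_h\int|\omega_1|^{2h}\dif\omega$. Since $\operatorname{tr}Q=1$, we have $\operatorname{tr}\Sigma(e_1)=m$. The beta integral gives
$$
c_h\int_{\mS^{d-1}}|\omega_1|^{2h+2}\dif\omega=m\,\frac{1+2h}{d+2h},\qquad\text{and so}\qquad\Sigma_{11}(e_1)=m\,\frac{1+2h\wp}{d+2h}.
$$
Therefore
$$
\Lambda=\frac{am}{2}\cdot\frac{d-4h^2\wp}{d+2h}.
$$
It remains to recall that $2h=\alpha+2\beta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pot}]
We take $Q(\omega)=q(\omega)\,\omega\otimes\omega$, with $q$ smooth, even and positive. The $k$-th Fourier coefficient of $\fb$ is then parallel to $k$, so $\fb=\nabla V$ for a periodic function $V$. We shall choose $q$ so that $\Lambda<0$.

Fix $\theta\in(a,1)$. For small $\iota>0$, put
$$
\phi(\zeta):=\sum_{i=1}^dy_i^{\theta/2},\qquad y_i:=\zeta_i^2+\iota^2|\zeta|^2,\qquad\sK_0:=\sum_{j=1}^d|\zeta_j|^{2h}\partial_j^2.
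$$
On the unit sphere, direct differentiation gives
\begin{align*}
\partial_j^2y_i^{\theta/2}&\leq\theta\iota^2y_i^{\theta/2-1}\leq\theta\iota^\theta\qquad(j\neq i),\\
\partial_i^2y_i^{\theta/2}&\leq\theta(1+\iota^2)\,y_i^{\theta/2-2}\big(\iota^2-(1-\theta)\zeta_i^2\big).
\end{align*}
The last bound is positive only when $\zeta_i^2<\iota^2/(1-\theta)$. Hence $|\zeta_i|^{2h}\partial_i^2y_i^{\theta/2}\leq C\iota^{\theta-a}$ for every $i$. At least one index satisfies $\zeta_i^2\geq1/d$, and for that index the same expression is at most $-c$, uniformly for small $\iota$. We can therefore fix $\iota$ such that $\sK_0\phi<0$ on the unit sphere.

Let the measure $q(\omega)\dif\omega$ converge weakly to $\sum_i(\delta_{e_i}+\delta_{-e_i})$. By \eqref{Sigma}, the coefficients of $\sK$ converge to those of $c_h\sK_0$, uniformly on the unit sphere. So we can choose $q$ with $\sK\phi<0$ on $\mR^d\setminus\{0\}$. The function $\psi:=\phi^{a/\theta}$ is positive and homogeneous of degree $a$. Since $a/\theta<1$, the chain rule as in \eqref{chain} gives $\sK\psi<0$.

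Let $\zeta_0$ be a point where $\Psi/\psi$ attains its maximum $m_0>0$. Then $\Psi-m_0\psi$ has a maximum at $\zeta_0$, so
$$
\sK\Psi(\zeta_0)\leq m_0\sK\psi(\zeta_0)<0.
$$
Thus $\Lambda<0$.

Finally, fix a realization for which Proposition \ref{env} holds. Multiplying $\fb$ by $\kappa_0\neq0$ multiplies $\Gamma$, $\Sigma$ and $\Lambda$ by $\kappa_0^2$, and the conclusions of that proposition remain true. The proof of Theorem \ref{main}(ii) therefore applies to $\kappa_0\nabla V+b_*$.
\end{proof}

\end{document}
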